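\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{con}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\wT}{\widetilde{\Theta}}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\TOP{TOP}
\DeclareMathOperator\Wh{Wh}
\DeclareMathOperator\St{St}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Homeo{Homeo}
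\DeclareMathOperator\Map{Map}
\DeclareMathOperator\pr{pr}

\title{Classifying pseudo-isotopies of topological 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact, oriented 4-manifold with good fundamental group, we find generators for the group of topological pseudo-isotopies on which both Hatcher-Wagoner obstructions vanish. The generators are theta graph classes, indexed by pairs of elements of the fundamental group, and they are trivial whenever the equivariant intersection form takes the value one. Hence the high-dimensional classification of pseudo-isotopies holds for these manifolds after a single connected sum with $\CP^2$ or $S^2\times S^2$. We also deduce that closed, oriented 4-manifolds with finite fundamental group have finitely presented topological mapping class groups.
\end{abstract}

\maketitle

\section{Introduction}

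A \emph{pseudo-isotopy} of a compact manifold $X$ is a homeomorphism of $X\times I$ which fixes $X\times\{0\}\cup\partial X\times I$. The group
\[P(X):=\pi_0\mathcal{P}^{\TOP}(X,\partial X)\]
of their isotopy classes is what one must know, in addition to surgery theory, to classify the homeomorphisms of $X$ up to isotopy.

Write $\pi=\pi_1(X)$. In dimensions at least six, work of Cerf \cite{Cerf}, Hatcher-Wagoner \cite{HW} and Igusa \cite{Igusa}, carried over to the topological category in \cite{BLR}, gives an exact sequence
\begin{equation}\label{eq:HW}
K_3(\Z[\pi])\xrightarrow{\chi}\Wh_1(\pi;\Z/2\times\pi_2(X))\to P(X)\to \Wh_2(\pi)\to 0.
\end{equation}
In dimension four, Perron \cite{Perron} and Quinn \cite{Quinn86,GGHKP} proved that $P(X)$ is trivial if $\pi$ is. For general $\pi$, Galvin and Nonino \cite{GN} constructed homomorphisms
\[\Sigma^{\TOP}\colon P(X)\to\Wh_2(\pi),\qquad \Theta^{\TOP}\colon\ker\Sigma^{\TOP}\to\Wh_1(\pi;\Z/2\times\pi_2(X))/\chi,\]
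and showed that both are surjective when $\pi$ is good in the sense of Freedman-Quinn. Examples of Budney and Gabai \cite{BG23} show that these invariants do not detect everything. We determine what they miss.

\begin{thm}[Generators for the kernel]\label{thm:main}
Let $X$ be a compact, connected, oriented, topological 4-manifold with good fundamental group $\pi$. Let $\fa\subset\Z[\pi]$ be the two-sided ideal generated by the values of the equivariant intersection form $\lambda$ on $\pi_2(X)$. Then there is an exact sequence
\[
\Z[\pi]/\fa\otimes_{\Z}\Z[\pi]/\fa\xrightarrow{\ \theta\ }\ker\Sigma^{\TOP}\xrightarrow{\Theta^{\TOP}}\Wh_1(\pi;\Z/2\times\pi_2(X))/\chi\to 0.
\]
The image of $\theta$ is central in $P(X)$, and equals the kernel of the suspension map $S^+\colon P(X)\to P(X\times[-1,1])$.
\end{thm}

The pseudo-isotopy $\theta(g\otimes h)$ is explicit, and is supported near a wedge of two circles representing $g$ and $h$. It ends at a barbell diffeomorphism \cite{BG19} whose bar links each of its two unknotted cuffs once. Kosanovi\'c \cite{Kos} has identified such barbells with Watanabe's theta graph classes \cite{Wat}. When $\fa$ is the whole group ring, the left-hand term disappears.

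\begin{thm}[Completeness]\label{thm:complete}
Let $X$ be as in Theorem \ref{thm:main}, and suppose that $\lambda(a,b)=1$ for some $a,b\in\pi_2(X)$. Then a pseudo-isotopy of $X$ is isotopic to the identity if and only if $\Sigma^{\TOP}$ and $\Theta^{\TOP}$ vanish on it, and there is an exact sequence \eqref{eq:HW}. In particular, this holds if $X$ has $\CP^2$ or $S^2\times S^2$ as a connected summand.
\end{thm}

Theorem \ref{thm:main} also gives upper bounds on mapping class groups.

\begin{thm}[Finiteness]\label{thm:finite}
Let $X$ be a compact, connected, oriented, topological 4-manifold with finite fundamental group. Then $P(X)$ is polycyclic. If $X$ is closed, then the image of $\theta$ is finite and $\pi_0\Homeo(X)$ is finitely presented.
\end{thm}

The last statement fails for closed hyperbolic 4-manifolds \cite{BG23}. Its smooth analogue fails even for simply-connected 4-manifolds, by results of Baraglia and Konno (see \cite{Konno}).

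\begin{remark}
We do not compute the kernel of $\theta$ in general. Its image can be large: for $S^1\times D^3$ the targets of $\Sigma^{\TOP}$ and $\Theta^{\TOP}$ are torsion groups, so the image has infinite rank by \cite{BG23}.
\end{remark}

\subsection{Background}
Earlier results in the non-simply-connected case are mostly lower bounds. Singh \cite{Singh} realised the smooth Hatcher-Wagoner invariants after stabilisation, and Galvin-Nonino removed the stabilisation in the topological category. Other pseudo-isotopies have been detected by configuration spaces \cite{BG19,BG23,Wat} and by the Dax invariant \cite{Cha}; the introduction of \cite{Cha} surveys recent progress. Gabai, Gay, Hartman, Krushkal and Powell \cite[\S1.2]{GGHKP} point out that no extension of the Perron-Quinn theorem to non-trivial fundamental groups was known. Theorem \ref{thm:main} is such an extension. Its proof uses neither the Perron-Quinn theorem nor Quinn's replacement criterion.

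Several of our tools come from the smooth category. Finger and Whitney discs were used to describe pseudo-isotopies by Quinn \cite{Quinn86}, and factorising through a third system of discs is due to Gabai \cite{Gabai}. Pseudo-isotopies coming from loops of circles, and relations between the resulting diffeomorphisms, were studied by Budney-Gabai \cite{BG19}, Gay \cite{Gay}, Gay-Hartman \cite{GH} and Kosanovi\'c \cite{Kos}. The invariant $\Theta$ was computed on barbell examples in \cite{FGHK}. Section \ref{sec:circles} adapts ideas from these papers. The main new arguments are in Sections \ref{sec:whitney} and \ref{sec:compare}.

\subsection{Outline}
An element of $\ker\Sigma^{\TOP}$ is described by attaching spheres $A$ and belt spheres $B$ in a middle level, together with two systems $V$ and $W$ of Whitney discs. Each system determines a parallel copy of $B$, denoted $B^V$ or $B^W$, which is geometrically dual to $A$. We try to isotope $A$, in the complement of $B^V\cup B^W$, until it is dual to $B$ as well. If this succeeds, then each of the two parallelisms can be traded for a family of 1- and 2-handles. Such a family is a loop of circles, and can be analysed by general position.

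The disc embedding theorem does not directly give this isotopy. The fundamental group of the complement of $B\cup B^V\cup B^W$ maps onto $\pi*\Z$, so we cannot expect it to be good. Instead we tube $A$ along $B$ and compress the resulting surface in a new way, using no disc embedding. To show that the result is isotopic to $A$ we may forget $B$. What remains is a Whitney trick in the complement of $B^V\cup B^W$, and finger moves turn the fundamental group of this complement into an extension of $\pi$ by an abelian group.

The argument needs a condition on the boundaries of $V$ and $W$. Arranging it produces the $\Z/2$ summands of $\Wh_1$. Finally, we realise the relations imposed by $\chi$ using an action of the Steinberg group on 5-dimensional 2-handlebodies.

\subsection{Organisation}
Section \ref{sec:background} fixes notation. In Section \ref{sec:circles} we study loops of circles and define $\theta$. In Section \ref{sec:whitney} we prove our version of the Whitney trick, and in Section \ref{sec:compare} we use it to compare Whitney systems. In Section \ref{sec:slides} we treat handle slides and prove Theorems \ref{thm:main} and \ref{thm:complete}. Section \ref{sec:finite} contains the proof of Theorem \ref{thm:finite}.

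\section{Background notions}\label{sec:background}

From now on $X$ is a compact, connected, oriented, topological 4-manifold and $\pi=\pi_1(X)$. Submanifolds are locally flat. We freely use the standard moves on immersed surfaces, topological transversality, normal bundles, and the smoothability of 0-handles, 1-handles and $X\sm\{\mathrm{pt}\}$ \cite[Chapters 1, 8, 9]{FQ}. A subset is \emph{$\pi_1$-negligible} if the inclusion of its complement is an isomorphism on $\pi_1$.

The \emph{disc embedding theorem} \cite[5.1A]{FQ}, \cite{DET} concerns properly immersed discs in a 4-manifold with good fundamental group. If they have framed, algebraically dual spheres with vanishing intersection and self-intersection numbers, then their framed boundaries bound disjointly embedded discs. We only apply it to framed Whitney discs in the complement of a $\pi_1$-negligible union of surfaces. The Clifford tori, surgered along null-homotopies of the meridians, then provide the required spheres. Abelian groups are good, as are extensions of good groups by good groups \cite[Chapter 19]{DET}.

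\subsection{Pseudo-isotopies and trivialisations}
Extension by the identity makes $P$ a functor on codimension zero embeddings. Let $S^+$ be the suspension and $\ol{G}$ the dual of $G$, as in \cite[\S2.3, \S8]{GN}. We need three elementary facts.
\begin{enumerate}[(P1)]
\item $P(D^4)$ is trivial, by the Alexander trick.
\item If $f=F|_{X\times\{1\}}$, then $FGF^{-1}=f_*G$ in $P(X)$. To see this, compress $F$ into $X\times[0,1/2]$, extending it by $f\times\Id$, and compress $G$ into $X\times[1/2,1]$.
\item If $S^+G$ is trivial, then $\ol{G}=G^{-1}$. Indeed, the top of $S^+G$ is $G$ stacked with its reflection, and as a pseudo-isotopy of $X$ this represents $G\ol{G}$.
\end{enumerate}

Let $H$ be a cobordism starting at $X$ which is a product over $\partial X$. A \emph{trivialisation} of $H$ is an isotopy class of homeomorphisms $X\times I\to H$ which are the identity on $X\times\{0\}\cup\partial X\times I$. Two trivialisations $s,t$ differ by $s^{-1}t\in P(X)$. Turning $H$ upside down replaces this difference by its dual, up to an identification of the two ends.

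\subsection{Whitney systems}
A \emph{pair} $(A,B)$ in an oriented 4-manifold $Z$ consists of two families $A=\bigsqcup A_i$ and $B=\bigsqcup B_i$, each of $n$ disjointly embedded, framed 2-spheres. Let $H(A,B)$ be the result of attaching 3-handles to $Z\times I$ along $B\times\{0\}$ and $A\times\{1\}$. We identify its lower end $Z_B$ with $X$. Seen from there, it has 2-handles with belt spheres $B$ and 3-handles with attaching spheres $A$. By isotopy extension, a path of pairs identifies the corresponding cobordisms.

We say that $A$ is \emph{dual} to $B$ if $A_i$ meets $B_i$ transversely in one point and misses $B_j$ for $j\neq i$. Then $H(A,B)$ is a product outside $n$ 4-balls in $X$, over which the handles cancel. By (P1) it has a preferred trivialisation, and this is constant along paths of dual pairs. So a path $\fp$ with dual ends gives two trivialisations, whose difference we denote by $F(\fp)\in P(X)$. It is unchanged by homotopies of $\fp$ during which the ends stay dual.

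\begin{definition}
A \emph{Whitney system} $V$ for a transverse pair $(A,B)$ is a collection of disjointly embedded, framed Whitney discs, with interiors disjoint from $A\cup B$, such that the Whitney moves make $A$ dual to $B$. It determines a trivialisation $t_V$ of $H(A,B)$. For two systems we put $F(V,W):=t_V^{-1}t_W$.
\end{definition}

Clearly $F(U,V)F(V,W)=F(U,W)$. A pair with a Whitney system $V$ arises from a dual pair by finger moves with finger discs $V$, so $\pi_1(Z)=\pi$ and $A\cup B$ is $\pi_1$-negligible. A smooth path with dual ends can be deformed so that all finger moves precede all Whitney moves \cite[\S2]{GGHKP}, and is then described by two Whitney systems.

\subsection{Computing the invariants}
Put $\Gamma=\Z/2\times\pi_2(X)$ and
\[\Lambda:=\Wh_1(\pi;\Gamma)=\Gamma[\pi]/\langle \gamma g-(h\gamma)hgh^{-1},\ \gamma\cdot1\rangle=\Wh_1(\pi;\Z/2)\oplus\Wh_1(\pi;\pi_2(X)).\]
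Let $\fp$ be a path of pairs with dual ends. In general position the traces of $A_i$ and $B_i$ meet in an arc and some circles $C$. Paths to $C$ in the two traces form a loop $g_C\in\pi$. Null-homotopies of $C$ in the two traces form a sphere $\sigma_C\in\pi_2(H(A,B))=\pi_2(X)$. The framing of $B_i$ induces a framing of $C$ in $A_i\times I$, whose parity is $\epsilon_C\in\Z/2$. The formula of Hatcher and Wagoner is
\[\wT(\fp):=\sum_C(\epsilon_C,\sigma_C)\,g_C\in\Lambda.\]
This is the image of a Pontryagin-Thom invariant in $\Omega_1^{\mathrm{fr}}(\Omega X)=\Gamma[\pi]$; the arcs can be discarded because they lie over $1\in\pi$. Hence $\wT$ is additive, natural, and unchanged by homotopies of $\fp$ during which the ends stay dual. Note that we have not divided by $\chi$.

\begin{lem}\label{lem:compute}
\begin{enumerate}[(i)]
\item Let $X$ be smooth. Consider a smooth path of handle decompositions of $X\times I$, with only 2- and 3-handles, from the product decomposition to a pair which has a topological Whitney system $W$. Then $\Sigma^{\TOP}(t_W)$ is the element of $\Wh_2(\pi)$ defined by the handle slides.
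\item For any $X$ and any two Whitney systems, $\Sigma^{\TOP}F(V,W)=0$, and $\Theta^{\TOP}F(V,W)$ is the class of $\wT(V,W)$ modulo $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
This is the method of \cite[\S\S6--7]{GN}. For (i), stabilise $X$ by copies of $S^2\times S^2$ in a ball over which nothing happens. By \cite[Theorem D]{CK}, $W$ becomes isotopic to a smooth Whitney system. The stabilised pseudo-isotopy is then isotopic to a smooth one, whose $\Sigma$ is given by the slides. If there are no slides, its $\Theta$ is given by $\wT$. The topological invariants agree with the smooth ones and are natural \cite[Theorem 1.1, Proposition 1.3]{GN}, and the collapse map shows that stabilisation is split injective on both targets. This proves (i), as well as the formula for $\Theta^{\TOP}$ when there are no slides.

For (ii), the triple $(A,B,V)$ comes from a standard dual pair by finger moves. So we are in the previous situation, without slides, over a compact smooth submanifold of $X\sm\{\mathrm{pt}\}$. We conclude by naturality.
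\end{proof}

\subsection{Dual spheres}
\begin{con}\label{con:G}
Let $Q$ be an oriented surface in an oriented 4-manifold $Y$. Let $D$ be a family of disjointly embedded, framed spheres, one for each component of $Q$, each meeting its component in one point and missing the others. Let $\Delta\subset Q$ be a small normal disc of $D$, and let $c\subset Q$ be an embedded arc meeting $\Delta$ exactly in its endpoints. Take the normal circle bundle of $Q$ over $c$, and cap it off with the two parallel copies of the sphere through $\partial c$. The result is an embedded sphere $G(c)\subset Y\sm(Q\cup D)$ with trivial normal bundle. It has the following properties.
\begin{enumerate}[(i)]
\item Disjoint arcs give disjoint spheres.
\item Let $U\subset Y\sm D$ be an immersed disc which meets $Q$ only along its boundary. If $\Delta$ and the circle bundle are small enough, then $G(c)$ meets $U$ once for each point of $c\cap\partial U$.
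\item Close $c$ up in $\Delta$ to a curve $\ol c$. Then $G(c)$ is obtained by an ambient surgery from the rim torus over $\ol c$. So if $\ol c$ is null-homotopic in $Y$, the two have the same equivariant intersection numbers in the exterior of $Q$.
\end{enumerate}
\end{con}

We use these spheres for the \emph{Norman trick}. Suppose that immersed discs have disjointly embedded, framed, geometrically dual spheres. Then tubing all double points into parallel copies of the spheres makes the discs disjointly embedded, without changing their framed boundaries.

\section{Pseudo-isotopies from loops of circles}\label{sec:circles}

In this section $\pi$ is arbitrary. All constructions take place in a smoothing of $X\sm\{\mathrm{pt}\}$.

\subsection{Producing the pseudo-isotopies}
Fix a 4-ball $D\subset X$ containing the basepoint. Let $E_n$ be obtained from $X\times I$ by attaching $n$ oriented 1-handles in $D\times\{1\}$. Its upper end is $X_n=X\#n(S^1\times S^3)$, with fundamental group $\Pi_n=\pi*\langle x_1,\dots,x_n\rangle$.

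A \emph{basis} is a family of $n$ disjoint framed circles in $D\#n(S^1\times S^3)$ which represents a free basis of $\langle x_1,\dots,x_n\rangle$. In the standard basis $\gamma$, the circle $\gamma_i$ meets the $i$-th belt 3-sphere once and misses the others. Homotopy implies isotopy for circles in a 4-manifold. So by sliding, permuting, reversing and twisting the 1-handles, any basis is carried to $\gamma$ by a homeomorphism of $E_n$ supported over $D$ and fixing $X\times\{0\}$.

By (P1), attaching 2-handles along a basis therefore gives a cobordism with a preferred trivialisation. An isotopy $\ell$ of framed circles in $X_n$ from one basis to another thus defines $c(\ell)\in P(X)$. We record two properties.
\begin{enumerate}[(C1)]
\item If the circles stay geometrically dual to the belt spheres, then $c(\ell)$ is trivial.
\item If $\gamma_j$ does not move, we may cancel it against the $j$-th 1-handle without changing $c(\ell)$. The other circles then move in $X_{n-1}\sm S_j$, where $S_j$ is the belt sphere of the 2-handle. This sphere bounds a 3-ball, namely the punctured belt sphere of the 1-handle, and the letter $x_j$ records a passage through that ball.
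\end{enumerate}

Let $S\subset X_n\sm\gamma$ be an oriented, generically immersed sphere, joined to $\gamma_i$ by an arc called the \emph{bar}. The \emph{sweep} of $\gamma_i$ over $S$ pushes a short piece of $\gamma_i$ along the bar, swings it once across $S$, and retracts it. Sweeps are additive: if $S$ is the tubed sum of two disjoint embedded spheres, then swinging across $S$ is the same as swinging across one and then the other.

\begin{definition}
A \emph{lasso} is a sweep of $\gamma_i$ over a meridian 2-sphere of some $\gamma_j$. Let $\LL(X)\subset P(X)$ be the subgroup generated by $c(\ell)$ for all lassos $\ell$ and all $n$.
\end{definition}

Equivalently, a lasso is a small loop around an immersion with one double point. This description is symmetric in the two strands, up to orientation. It also shows that a lasso is determined, up to inversion, by $i$, $j$ and the class of its bar in $\Pi_n$.

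\begin{lem}\label{lem:lasso}
The subgroup $\LL(X)$ is natural for oriented codimension zero embeddings, central in $P(X)$, killed by $S^+$, and closed under $G\mapsto\ol{G}$.
\end{lem}

\begin{proof}
A lasso is supported near a graph, and an embedding can be smoothed there. This gives naturality. The top of a pseudo-isotopy is homotopic to the identity, so it preserves the classes of bars, and centrality follows from (P2). Suspension preserves the handles and their attaching spheres \cite[Part I, Chapter I, \S5]{HW}. It therefore takes a lasso to the same loop of circles in a 5-manifold, where the double point can be avoided and the loop contracts. The last claim now follows from (P3).
\end{proof}

\subsection{Definition of \texorpdfstring{$\theta$}{theta}}
Take $n=2$ and write $x=x_1$, $y=x_2$. For $w\in\Pi_2$, let $d(w)\in\LL(X)$ come from the lasso whose bar runs from $\gamma_1$ to $\gamma_2$ along $w$. We write $\LL(X)$ additively, extend $d$ linearly, and set
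\[\theta(g\otimes h):=d(gyxh),\qquad g,h\in\pi.\]

\begin{prop}\label{prop:theta}
This formula defines a surjection $\theta\colon\Z[\pi]/\fa\otimes_\Z\Z[\pi]/\fa\to\LL(X)$, and $\theta(1\otimes1)=0$.
\end{prop}

\begin{proof}
The $d(w)$ generate $\LL(X)$. For a lasso between different circles this follows from (C2). For a lasso of $\gamma_i$ with itself, read (C2) backwards to introduce a handle pair whose belt 2-sphere is the meridian being swept over. The loop becomes a lasso between two different circles of a basis.

Cancel $\gamma_1$, so that $d(w)$ comes from a sweep of $\gamma_2$ over $S_1$. Cut the ball bounded by $S_1$ into smaller balls, each crossed once by the bar. For $a_k\in\pi*\langle y\rangle$ and $\epsilon_k=\pm1$, additivity of sweeps gives
\begin{equation}\label{eq:expand}
d(a_0x^{\epsilon_1}a_1\cdots x^{\epsilon_m}a_m)=\sum_{k=1}^m\epsilon_k\, d(a_0\cdots a_{k-1}\,x\,a_k\cdots a_m).
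\end{equation}
Here the case $m=0$ holds because the sweep contracts across the ball, and the signs come from applying additivity to words $axx^{-1}b$. By symmetry there is the same expansion in the letter $y$.

Next, carry the ball around a loop $u\in\pi*\langle y\rangle$ by an ambient isotopy fixing $\gamma_2$. This drags the bar along, and gives
\begin{equation}\label{eq:carry}
d(axb)=d(uau^{-1}xub),\qquad a,b\in\pi*\langle y\rangle.
\end{equation}
By the two expansions, $\LL(X)$ is generated by the elements $d(g_0yg_1xg_2)$ and $d(g_0xg_1yg_2)$ with $g_k\in\pi$. The first kind equals $\theta(g_1g_0\otimes g_1g_2)$, by \eqref{eq:carry} with $u=g_1$. For the second kind, apply \eqref{eq:carry} with $u=kyk^{-1}$ to $d(gxh)=0$ and expand in $y$:
\[0=d(kyk^{-1}gxh)-d(gkyk^{-1}xh)+d(gxkyk^{-1}h).\]
As $g,h,k\in\pi$ are arbitrary, every element of the second kind is a difference of two of the first. So the $\theta(g\otimes h)$ generate. The element $\theta(1\otimes1)$ is supported in $D$, and vanishes by (P1).

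It remains to factor through $\fa$. Represent $a,b\in\pi_2(X)$ by transverse immersed spheres in $X\sm D$. Let $\ell_1$ sweep $\gamma_1$ over $a$ along a bar which misses the 1-handles. Let $\ell_2$ sweep $\gamma_2$ over $b$ along a bar which runs from $b$ to $\gamma_2$ in the class $w$. Performing them independently gives a square of immersions. It has one double point for each $p\in a\cap b$, and the corresponding bar is $g_pw$, where $\lambda(a,b)=\sum\epsilon_pg_p$. So $c$ takes the boundary of the square to $\pm d(\lambda(a,b)w)$.

The two sides labelled $\ell_1$ contribute nothing, by (C1). The two sides labelled $\ell_2$ differ at most in the framing of the stationary circle $\gamma_1$. After cancelling $\gamma_1$ they are sweeps over the same sphere along isotopic bars, so their contributions cancel. Hence $d(\fa w)=0$ for all $w$, and by symmetry $d(w\fa)=0$.
\end{proof}

\subsection{Loops of circles up to homotopy}
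Let $\ell$ be a loop of embedded circles based at $\gamma$. Its trace consists of $n$ singular annuli in $X_n$. The $i$-th annulus meets the $i$-th belt sphere in an arc and some inessential circles $C$. As in the definition of $\wT$, each $C$ gives a loop and a sphere. Collapsing the 1-handles turns them into $g_C\in\pi$ and $\sigma_C\in\pi_2(X)$. Put
\[R(\ell):=\sum_C\sigma_C\,g_C\in\Wh_1(\pi;\pi_2(X)).\]
This is the image of a class in $H_1(\Omega X)=\pi_2(X)[\pi]$, and depends only on the homotopy class of $\ell$ as a loop of maps.

\begin{prop}\label{prop:rho0}
There is a homomorphism $\rho_0\colon\Wh_1(\pi;\pi_2(X))\to P(X)/\LL(X)$ such that $c(\ell)\equiv\rho_0(R(\ell))$ for every loop $\ell$, whichever framing is carried along it.
\end{prop}

\begin{proof}
A generic homotopy between loops of embeddings consists of immersions with finitely many double points in total, and each double point contributes a lasso (compare \cite{Dax}). Changing the initial framing amounts to twisting a 1-handle, which preserves the homotopy class of the loop. So $c$ induces a homomorphism
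\[\ol c\colon\pi_1\big(\Map(\textstyle\bigsqcup_n S^1,X_n),\gamma\big)\to P(X)/\LL(X).\]
The centraliser of $x_i$ is $\langle x_i\rangle$, and $\pi_2(X_n)=\Z[\Pi_n]\otimes_{\Z[\pi]}\pi_2(X)$. Hence the domain is generated by rotations of the circles, on which $\ol c$ and $R$ vanish, and by sweeps of $\gamma_i$ over classes $w\sigma$, with $w\in\Pi_n$ and $\sigma\in\pi_2(X)$. By (C2) we may delete the letters $x_j$ with $j\neq i$, and this does not affect $R$. So take $n=1$ and $x=x_1$. After changing $\sigma$, we may assume that $w$ lies in the normal closure of $x$. Let $f(w,\sigma)$ be the value of $\ol c$ on this sweep. These values commute with each other, as they lie in the image of $\pi_2(X_1)$, and they are additive in $\sigma$.

We claim that $f(uv,\sigma)=f(u,\sigma)f(v,\sigma)$. Take $n=2$ and $w=u(x)v(y)$, and sweep both $\gamma_1$ and $\gamma_2$ over $w\sigma$. By (C2), this loop has value $f(u,\sigma)f(v,\sigma)$. Throughout the loop, slide the second 2-handle over the first along a fixed band, so that its attaching circle becomes $\gamma_1^{-1}\gamma_2$. This does not change the value, since at both ends the slide takes place over $D$. As loops of based loops, the old circles are $\omega_tx$ and $\omega_ty$, where $\omega_t$ represents $w\sigma$. So after a homotopy the new circle is stationary at $x^{-1}y$. Cancelling it sets $y=x$, and leaves the sweep of $\gamma_1$ over $u(x)v(x)\sigma$. This proves the claim.

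Put $e(g,\sigma)=f(gxg^{-1},\sigma)$. Then $e(1,\sigma)$ is trivial, by (C1) and because $x\sigma$ and $\sigma$ give homotopic sweeps. Carrying $D$ around a loop $h$ shows that $e(hgh^{-1},h\sigma)=e(g,\sigma)$. So $\sigma g\mapsto e(g,\sigma)$ defines a homomorphism on $\Wh_1(\pi;\pi_2(X))$.

If $w=\prod g_kx^{\epsilon_k}g_k^{-1}$, the claim gives $f(w,\sigma)=\prod e(g_k,\sigma)^{\epsilon_k}$. On the other hand, the trace of the sweep has one circle $C$ for each passage of the bar through the belt sphere, so $R=\pm\sum\epsilon_k\,\sigma g_k^{\pm1}$. The two signs depend only on conventions. Composing with the corresponding automorphism of $\Wh_1(\pi;\pi_2(X))$ gives $\rho_0$.
\end{proof}

\section{A Whitney trick for spheres without duals}\label{sec:whitney}

In the next result $B$ need not be $\pi_1$-negligible, and its complement need not have good fundamental group.

\begin{thm}\label{thm:whitney}
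Let $Y$ be a connected, oriented 4-manifold, not necessarily compact, with good fundamental group. Let $A=\bigsqcup_{i=1}^n A_i$ be a properly embedded, oriented, $\pi_1$-negligible surface with $n$ components. Let $B=\bigsqcup_{i=1}^n B_i$ be disjointly embedded, framed, oriented spheres transverse to $A$. Suppose that all points of $A\cap B$, except for one point of each $A_i\cap B_i$, are paired with opposite signs by disjoint Whitney circles. Suppose that each circle has a push-off from $B$ which is null-homotopic in $Y\sm B$. Then a compactly supported isotopy of $A$ makes it dual to $B$.
\end{thm}

\begin{proof}
Tube $A$ to itself along the Whitney arcs in $B$. We obtain an oriented surface $Q$ which is dual to $B$, and hence $\pi_1$-negligible in $Y$. The $k$-th tube carries two curves meeting in one point: the pushed-off Whitney circle $a_k$ and the meridian $b_k$. Both are null-homotopic in $Y$.

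By a \emph{cap} we mean a disc attached to $Q$ along a curve, with interior disjoint from $Q$, over which the normal vector of the curve in $Q$ extends to a non-vanishing normal field. The curves $b_k$ bound small embedded caps $D_b$, each meeting $B$ once. Surgery of $Q$ along $D_b$ gives a surface isotopic to $A$.

\smallskip\noindent\emph{Step 1: the $a_k$ bound disjointly embedded caps $D_a\subset Y\sm B$ with $\lambda(D_a,D_b)=0$.} Here intersection numbers are taken in the exterior of $Q$, with values in $\Z[\pi_1(Y)]$.

Start with generic null-homotopies in $Y\sm B$. Correct their framings by boundary twists, and remove their intersections with $Q$ by tubing into parallel copies of $B$. This gives immersed caps $D_a\subset Y\sm B$.

Now apply Construction \ref{con:G} with $D=B$. Removing all the $a_k\cup b_k$ does not disconnect any component of $Q$. So there are disjoint arcs which close up to parallel copies of the $a_k$, each crossing $b_k$ once and missing the other curves. Call the resulting spheres $G_k$. Similarly, let $G_k'$ come from disjoint arcs which close up to parallel copies of the $b_k$. By property (iii), the $G_k$ are algebraically dual to $D_b$ and algebraically disjoint from $D_a$. The $G_k'$ are algebraically dual to $D_a$ and algebraically disjoint from $D_b$.

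Tube $D_a$ into copies of the $G_k$, along arcs in $Y\sm(Q\cup B)$, to achieve $\lambda(D_a,D_b)=0$. By properties (i) and (ii), we can then choose the $G_k'$ to be disjoint and geometrically dual to $D_a$. The Norman trick makes the caps $D_a$ disjointly embedded. It keeps them in $Y\sm B$ and does not change $\lambda(D_a,D_b)$.

Surgery of $Q$ along $D_a$ gives a surface $A'$ which is dual to $B$. It remains to show that $A'$ is isotopic to $A$ in $Y$, and from here on we ignore $B$.

\smallskip\noindent\emph{Step 2: $D_a$ can be isotoped off $D_b$ in the exterior of $Q$.} This exterior has good fundamental group $\pi_1(Y)$. In it, $D_a$ is $\pi_1$-negligible because it has geometric duals. So is $D_b$, because the exterior of $Q\cup D_b$ is the exterior of $A$ with some arcs removed, and $A$ is $\pi_1$-negligible.

We can now follow the proof of the $s$-cobordism theorem \cite[7.1]{FQ}. Let $N$ be the kernel of $\pi_1(Y\sm(Q\cup D_a\cup D_b))\to\pi_1(Y)$. It is normally generated by the meridians of $D_a$, and also by those of $D_b$. It is perfect, because of the algebraic duals $G_k$ and $G_k'$. So each meridian is a product of commutators between conjugates of meridians of the two kinds. Finitely many finger moves of $D_a$ through $D_b$ kill these commutators, and make $D_a\cup D_b$ $\pi_1$-negligible.

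Since $\lambda(D_a,D_b)=0$, the intersection points can be paired by immersed Whitney discs in the complement of $D_a\cup D_b$. The classes $G_k'$, which have self-intersection zero, are now represented by immersed geometric duals to $D_a$ which miss $D_b$. Boundary twists, tubing into these duals, and interior twists therefore correct the framings. The disc embedding theorem gives embedded Whitney discs, and the Whitney moves complete Step 2.

\smallskip
A neighbourhood of the $k$-th tube and its two disjoint caps is now the standard capped torus in a 4-ball, where the surgeries along the two caps are isotopic relative to the boundary \cite[2.3]{FQ}. Hence $A'$ is isotopic to $A$. Every step had compact support.
\end{proof}

\section{Comparing Whitney systems}\label{sec:compare}

We will show that $F(V,W)$ is determined, modulo $\LL(X)$, by $\wT(V,W)$.

\subsection{Trading parallel spheres for circles}
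A \emph{collar} on $B$ is a framed embedding $\Omega\colon B\times[0,1]\to Z$ with $\Omega_0=B$. It gives a path of pairs $(A,\Omega_s)$.

\begin{lem}\label{lem:collar}
Let $V$ be a Whitney system for $(A,B)$. There is a collar $\Omega$ on $B$, with far end $B^V:=\Omega_1$, such that:
\begin{enumerate}[(i)]
\item $B^V$ is dual to $A$ and disjoint from $V$, and the path $(A,\Omega_s)$ induces $t_V$;
\item $A\cap\Omega$ consists of an arc joining each two points paired by $V$, and an arc from each unpaired point to $B^V$;
\item $\pi_1(Z\sm(A\cup B\cup B^V))\cong\pi_1(Z\sm(B\cup B^V))$ is the free product of $\pi$ with the free group on $n$ meridians of $B^V$.
\end{enumerate}
\end{lem}

\begin{proof}
The pair arises from a dual pair $(A',B)$ by finger moves on $A'$. Choose a thin collar which meets $A'$ in $n$ short arcs and meets the finger arcs only at their ends. Then take the fingers to be much thinner than the collar. The tip of each finger meets $\Omega$ in one arc, which gives (ii). The isotopy from $A$ to $A'$ misses $B^V$, and every $\Omega_s$ is dual to $A'$, which gives (i). We have $\pi_1(Z\sm\Omega)=\pi$, and gluing back the interiors of the $n$ copies of $S^2\times I$ adds $n$ free generators. Removing $A$ changes nothing, because parallel copies of $B^V$ are dual to $A$.
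\end{proof}

\begin{lem}\label{lem:trade}
Suppose that $A$ is dual to both ends $B$ and $B'$ of a collar $\Omega$. Then the path $\fp=(A,\Omega_s)$ has $F(\fp)=c(\ell)$ and $\wT(\fp)=R(\ell)$ for some loop of circles $\ell$.
\end{lem}

\begin{proof}
We use the following form of the dovetail move twice. Let $k$-handles $h_0$ and $h_1$ be attached along the ends of a framed cylinder $S^{k-1}\times I$. Attach a $(k+1)$-handle along the union of the cylinder and the two cores. It can be cancelled against either $h_1$ or $h_0$. The resulting identification between the cobordisms with the single handle $h_0$ or $h_1$ is the one induced by the isotopy along the cylinder. Indeed, the three handles form a copy of $D^k\times I\times D^{4-k}$. As a short interval $J$ moves across $I$, the slices $D^k\times J\times D^{4-k}$ form a path of $k$-handles from $h_0$ to $h_1$. The remainder consists of balls attached along balls, which can be absorbed continuously.

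Enlarge $H(A,B)$ downwards by attaching 3-handles along $B'$, and then 4-handles along the 3-spheres formed by $\Omega$ and the cores. Seen from below, the new cobordism $H^+$ has $n$ 1-handles, $2n$ 2-handles, and the 3-handles along $A$. Let $\gamma$ and $\gamma'$ be the attaching circles of the 2-handles with belt spheres $B$ and $B'$. Both families are geometrically dual to the belt spheres of the 1-handles. So $H^+$ has two trivialisations:
\begin{itemize}
\item $s$ cancels the 1-handles against $\gamma'$, and $\gamma$ against $A$;
\item $t$ cancels the 1-handles against $\gamma$, and $\gamma'$ against $A$.
\end{itemize}
The dovetail move, upside down with $k=3$, gives $s^{-1}t=F(\fp)$.

Since $A$ is dual to $B$ and to $B'$, it consists of the cores of the 2-handles together with embedded annuli in $X_n$ from $\gamma'$ to $\gamma$. The dovetail move with $k=2$ shows that $s^{-1}t$ comes from the isotopy of circles along these annuli.

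We may take $\gamma'$ to be the standard basis and $\gamma$ to be smooth. Each annulus has a meridian sphere of $\gamma'$ as a smooth geometric dual, so by \cite[Theorem C]{CK} it can be smoothed by an isotopy relative to its boundary. The circle $\gamma_i$ represents some $x_ig$, with $g\in\pi$, which is conjugate to $x_i$. Hence $g=1$, and we can close up the isotopy to a loop $\ell$ through circles dual to the belt spheres. Thus $F(\fp)=c(\ell)$.

The circles which compute $\wT(\fp)$ are those of $A_i\cap\Omega(B_i\times I)$. These are the circles in which the $i$-th annulus meets the $i$-th belt sphere, and they carry the same loops and spheres. Each is framed in $A_i\times I$ by the time direction and its normal in $A_i$, which is the zero framing. Orienting the circles in the definition of $R$ to match, we get $\wT(\fp)=R(\ell)$.
\end{proof}

\subsection{Whitney systems with compatible boundaries}
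We write $\partial W$ for the boundary of $W$, pushed slightly into $W$ so that it misses $A\cup B$.

\begin{prop}\label{prop:compatible}
Let $\pi$ be good. Let $V$ and $W$ be Whitney systems for $(A,B)$ such that every component of $\partial W$ is null-homotopic in $Z\sm(B\cup B^V)$. Then $\wT(V,W)\in\Wh_1(\pi;\pi_2(X))$, and $F(V,W)\equiv\rho_0(\wT(V,W))$ modulo $\LL(X)$.
\end{prop}

\begin{proof}
Make $B^V$ and $B^W$ transverse. Put $M=Z\sm(A\cup B)$ and $G=\pi_1(M\sm(B^V\cup B^W))$. Let $N_V$ and $N_W$ be the normal closures in $G$ of the meridians of $B^V$ and of $B^W$. By Lemma \ref{lem:collar}, the meridians of $A$ lie in $N_V\cap N_W$. So do the components of $\partial W$: they bound $W$ in $M\sm B^W$, and they are null-homotopic in $M\sm B^V$ by hypothesis and Lemma \ref{lem:collar}(iii).

\smallskip\noindent\emph{Step 1: $N_V\cap N_W=[N_V,N_W]$.} This is an instance of the Brown-Loday sequence \cite{BL}, but a direct proof is short. Let $K=N_VN_W=\ker(G\to\pi)$. By Lemma \ref{lem:collar}(iii), $K/N_W$ is free on the $\pi$-conjugates of the meridians of $B^V$. It lifts to a subgroup $\Phi_V\subset N_V$, and likewise $K/N_V$ lifts to $\Phi_W\subset N_W$. The group $T=(N_V\cap N_W)/[N_V,N_W]$ is central in $K/[N_V,N_W]$, and so
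\[K/[N_V,N_W]\cong T\times\Phi_V\times\Phi_W.\]
Hence $T$ is the kernel of $H_1(K)\to H_1(\Phi_V)\oplus H_1(\Phi_W)$. But $H_1(K)$ is generated by the $\pi$-translates of the $2n$ meridians, and these map bijectively to a basis of the target. So $T$ is trivial.

\smallskip\noindent\emph{Step 2: killing $[N_V,N_W]$.} A finger move of $B^W$ through $B^V$ inside $M$ changes $G$ by killing one commutator $[m,um'u^{-1}]$. Here $m$ and $m'$ are meridians of the two components involved, and $u\in G$ is given by the finger arc. This observation is Casson's \cite[1.5]{FQ}. The move is realised by an ambient isotopy fixing $A\cup B$. So it carries the collar of $W$ to another collar which induces $t_W$.

We may need infinitely many moves. Choose a finite connected graph $L\subset M$ which meets each component of $B^V$ and of $B^W$ in one univalent vertex, and which carries $G$ after these vertices are removed. Enumerate the commutators above. Inductively choose closed regular neighbourhoods $O_1\supset O_2\supset\cdots$ in $M$, shrinking to $L$, and kill the $j$-th commutator by a finger move inside $O_j\sm O_{j+1}$. Let $B^W_{(j)}$ be the result of the first $j$ moves. The open sets
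\[Y_j=\operatorname{int}Z\sm(B^V\cup B^W_{(j)}\cup O_{j+1})\]
increase with $j$. Let $Y$ be their union. Removing a neighbourhood of a graph does not affect fundamental groups, so $\pi_1(Y\cap M)=G/[N_V,N_W]$.

The kernel of $\pi_1(Y)\to\pi$ is the image of $N_V$, because $B^W$ is $\pi_1$-negligible in $Z$. For the same reason it is the image of $N_W$. These images commute, so the kernel is abelian and $\pi_1(Y)$ is good. By Step 1, the meridians of $A$ and the components of $\partial W$ are null-homotopic in $Y\cap M$.

\smallskip\noindent\emph{Step 3: the isotopy.} Theorem \ref{thm:whitney} now applies to $A\cap Y$ and $B$. The resulting isotopy is supported in some $Y_j$. Replace $B^W$ by $B^W_{(j)}$. We have then isotoped $A$, in the complement of $B^V\cup B^W$, to spheres $A'$ which are dual to each of $B^V$, $B$ and $B^W$.

Both $F(V,W)$ and $\wT(V,W)$ are computed by the path which fixes $A$ and moves $B^V$ to $B$ to $B^W$ along the two collars. Our isotopy deforms this path, with dual ends throughout, to the same path with $A'$ in place of $A$. Apply Lemma \ref{lem:trade} and Proposition \ref{prop:rho0} to its two halves.
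\end{proof}

\subsection{Twisting a Whitney disc}
The curve $\partial W$ is determined by its arcs $\alpha\subset A$ and $\beta\subset B$, a normal field to $A$ along $\alpha$, and a normal field to $B$ along $\beta$. Two Whitney discs with the same arcs therefore differ by two winding numbers $(r_A,r_B)$.

Take $X=S^1\times D^3$, with $\pi=\langle z\rangle$. Let $(A,B)$ be obtained from a dual pair with $n=1$ by one finger move with group element $z$, and let $V$ be the finger disc. Suppose that $r_A+r_B$ is even. Perform $r_A$ boundary twists on $V$ around $A$ and $r_B$ around $B$. Tube the new intersections into framed dual spheres, and correct the framing by interior twists. As $\Z$ is good, we obtain an embedded Whitney disc $V(r_A,r_B)$ with these winding numbers. Put
\[\tau:=F(V,V(1,1))\in P(S^1\times D^3).\]
This is essentially the construction of \cite[\S7.1]{GN}.

\begin{lem}\label{lem:twist}
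Let $W$ be a Whitney disc for this pair with the same arcs as $V$ and winding numbers $(r_A,r_B)$. Then $\wT(V,W)=r_B\,z$. Modulo $\LL(S^1\times D^3)$ we have $\tau^2\equiv1$ and $F(V,W)\equiv\tau^{r_B}$.
\end{lem}

\begin{proof}
The traces meet in a single circle $C$, which bounds the rectangle swept out by $\alpha$ in $A\times I$. The inward normal of this rectangle winds $r_B$ times around $B$. This computes $\wT$ (compare \cite[\S8]{Singh}).

Call two Whitney discs equivalent if their trivialisations differ by an element of $\LL$. Since $\pi_2(S^1\times D^3)=0$, Proposition \ref{prop:compatible} shows that discs with the same arcs and the same $r_B$ are equivalent. Turning the cobordism upside down and using Lemma \ref{lem:lasso}, so are discs with the same arcs and the same $r_A$. Let $\epsilon\in\{0,1\}$ be the parity of $r_B$. Then $W$ is equivalent to $V(\epsilon,r_B)$, and hence to $V(\epsilon,\epsilon)$. So $F(V,W)\equiv\tau^\epsilon$.

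A finger move is determined up to isotopy by its group element. So we may apply this conclusion with $V(1,1)$ as the finger disc and $V$ as the Whitney disc. This gives $\tau^{-1}\equiv\tau$.
\end{proof}

Return to a general $X$. For $g\in\pi$, let $\tau(g)\in P(X)/\LL(X)$ be the image of $\tau$ under an oriented embedding $S^1\times D^3\to X$ with core $g$. Changing the framing of the core replaces $\tau$ by another element of the kind considered in Lemma \ref{lem:twist}, with $r_B$ odd. So $\tau(g)$ depends only on the conjugacy class of $g$. It has order at most two, it is central by (P2), and $\tau(1)$ is trivial by (P1). Hence $\rho_0$ extends to a homomorphism
\[\rho\colon\Lambda\to P(X)/\LL(X),\qquad \rho((1,0)g)=\tau(g).\]

\subsection{General Whitney systems}

\begin{thm}\label{thm:compare}
If $\pi$ is good, then $F(V,W)\equiv\rho(\wT(V,W))$ modulo $\LL(X)$ for any two Whitney systems $V$ and $W$.
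\end{thm}

\begin{proof}
Both sides are multiplicative under factorisation. We pass from $V$ to $W$ in three steps, and check the formula for each.

\smallskip\noindent\emph{Step 1: changing the pairing and the arcs on $A$.} Regard $V$ as the finger discs for finger moves on a dual pair. Take a punctured $\#n(S^2\times S^2)\subset Z$ containing the dual pair, and add one 1-handle for each non-trivial group element which occurs among the fingers. After isotoping the finger arcs, the resulting submanifold $N$ contains $A\cup B\cup V$. Two points of $A_i\cap B_j$ with the same group element in $\pi$ then have the same group element in $\pi_1(N)$. So the Whitney circles of $W$ are null-homotopic in $N$. The surgered manifolds $N_A$ and $N_B$ are 1-handlebodies.

Apply Lemma \ref{lem:collar} in $N$ with the roles of $A$ and $B$ exchanged, to get a collar $\Omega$ from $A$ to $A^V$. The pairings of $V$ and $W$ together form cycles and paths, and $B\cap\Omega$ consists of disjoint arcs in a union of 2-spheres. So the pairing of $W$ can be realised by disjoint arcs in $B$ whose interiors miss $\Omega$. Join these to the arcs of $W$ in $A$, and push the latter off $A$ avoiding the direction of $\Omega$. The resulting Whitney circles lie in $N\sm\Omega$ and are null-homotopic there, since $\pi_1(N\sm\Omega)=\pi_1(N)$. By Lemma \ref{lem:collar}(iii) they bound immersed discs in $N\sm(A\cup B\cup A^V)$.

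Correct the framings by boundary twists around $B$, tubing the new intersections into parallel copies of $A^V$. Apply Construction \ref{con:G} with $Q=B$ and $D=A^V$, using disjoint arcs $c$ which miss $A$ and each encircle one endpoint of one Whitney arc. The spheres $G(c)$ miss $A\cup B\cup A^V$ and are geometrically dual to the discs. The Norman trick gives a Whitney system $U\subset N\sm A^V$ which has the same arcs on $A$ as $W$.

Moving $B$ across $U$ makes it dual to both $A$ and $A^V$. By Lemma \ref{lem:trade} upside down, $t_V$ and $t_U$ differ by the dual of some $c(\ell)\in P(N_A)$. As $\pi_2(N_A)=0$, Proposition \ref{prop:rho0} and Lemma \ref{lem:lasso} give $F(V,U)\in\LL(N_B)$. This is killed by suspension, so its $\Theta^{\TOP}$ vanishes. The map $\chi$ is zero for a 1-handlebody \cite{Igusa}, so Lemma \ref{lem:compute}(ii) gives $\wT(V,U)=0$. By naturality the formula holds for $(V,U)$ in $X$.

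\smallskip\noindent\emph{Step 2: changing the twisting.} Corresponding components of $\partial U$ and $\partial W$ follow the same arc in $A$, and then two paths in the normal circle bundle of a sphere $B_j$. These paths differ by $r$ meridians of $B_j$, for some $r\in\Z$. We correct this one disc at a time.

Perform the Whitney moves on all other discs of $U$, leaving one finger from $A_i$ to $B_j$. A neighbourhood of this finger and the dual pairs involved lies over $S^1\times D^3$ if $i=j$, and over $D^4$ otherwise. In this neighbourhood, replace the disc by one with winding numbers $(r,r)$, constructed as above. We may assume that it misses the other finger arcs, so we obtain a new Whitney system. The formula holds for this change, by Lemma \ref{lem:twist} if $i=j$, and because both sides are trivial if $i\neq j$. Let $U'$ be the final system.

\smallskip\noindent\emph{Step 3.} Now $\partial W$ is homotopic to $\partial U'$ in $Z\sm(B\cup B^{U'})$, where $\partial U'$ bounds $U'$. So the formula holds for $(U',W)$ by Proposition \ref{prop:compatible}.
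\end{proof}

\section{Handle slides}\label{sec:slides}

\subsection{Realising the Steinberg relations}
Let $C_n$ be obtained from $X\times I$ by attaching $n$ trivial 2-handles, and let $(A,B)$ be the standard dual pair in its upper end. For $i\neq j$ and $g\in\pi$, remove the $i$-th handle, sweep its attaching circle over $A_j$ along a bar representing $g$, and reattach it. This gives a homeomorphism $\varphi_{ij}^g$ of $C_n$ which fixes $X\times\{0\}\cup\partial X\times I$. It is supported in the smooth part, and is smooth there. Its isotopy class is well-defined, since $A_j$ is $\pi_1$-negligible. It realises a handle slide, and takes $A_i$ to the tubed sum of $A_i$ with a parallel copy of $A_j$.

\begin{lem}\label{lem:steinberg}
Up to smooth isotopy, the $\varphi_{ij}^g$ satisfy the relations
\[[x_{ij}^g,x_{kl}^h]=1\quad(j\neq k,\ i\neq l),\qquad [x_{ij}^g,x_{jk}^h]=x_{ik}^{gh}\quad(i\neq k),\]
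which present the Steinberg group $\St=\St(\Z[\pi])$.
\end{lem}

\begin{proof}
We compose maps in the order which matches matrix multiplication. In the first case the two sweeps can be made over disjoint spheres and along disjoint bars, so they commute. In the second case $\varphi_{jk}^h$ is supported away from the $i$-th handle. It conjugates $\varphi_{ij}^g$ to the sweep over the tubed sum of $A_j$ and $A_k$. By additivity of sweeps this is $\varphi_{ij}^g\varphi_{ik}^{gh}$.
\end{proof}

\subsection{Realisation for \texorpdfstring{$\chi$}{chi}}
We recall the homotopy-theoretic description of $\chi$ \cite{Igusa,Wald}. Let $\mathcal{G}$ be the monoid of self-equivalences of $X\vee\bigvee_nS^k$ over and under $X$, stabilised in $n$ and $k$. Then $\pi_0\mathcal{G}=\GL:=\GL(\Z[\pi])$, and $\pi_1\mathcal{G}$ is the group of matrices over $\Omega_1^{\mathrm{fr}}(\Omega X)=\Gamma[\pi]$. The relative group $\pi_3(B\GL^+,B\mathcal{G}^+)$ is the group of coinvariants of $\pi_1\mathcal{G}$, and $\chi$ is the composite
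\[K_3(\Z[\pi])=\pi_3(B\GL^+)\to\pi_3(B\GL^+,B\mathcal{G}^+)\xrightarrow{\ \mathrm{trace}\ }\Lambda.\]
It depends only on the Postnikov 2-type of $X$, which we use in place of $X$ to define $\mathcal{G}$.

\begin{prop}\label{prop:chi}
If $\pi$ is good, then $\rho\circ\chi$ is trivial.
\end{prop}

\begin{proof}
Let $K$ be the 2-complex of the presentation in Lemma \ref{lem:steinberg}. The maps and isotopies of that lemma can be chosen to fix a small ball in which further handles are attached. So over the finite subcomplexes of $K$ they define compatible bundles with fibres $C_n\simeq X\vee\bigvee_nS^2$, trivialised on $X$. The maps from $C_n$ to the 2-type which extend the given map on $X$ and kill $A$ form a contractible space, preserved by the slides. We therefore obtain a map $K\to B\mathcal{G}$ over $B\St\to B\GL$.

We have $K_3(\Z[\pi])=\pi_3(B\St^+)$. By the Hurewicz theorem, $\pi_3(B\St^+,K^+)=H_3(B\St,K)$ is the group of coinvariants of $\pi_2(K)$. By naturality, every element $\xi$ of the image of $\chi$ is the trace of a class in $\pi_1\mathcal{G}$ which comes from $\pi_2(K)$. Such a class is represented by a loop $h_t$ of homeomorphisms of $C_n$ fixing $X$, smooth and supported in the smooth part.

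Consider the loop of pairs $\fp=(h_t(A),B)$. The entries of the matrix of $h_t$ are the Pontryagin-Thom invariants of the intersections of $h_t(A_i)$ with $B_j$, so $\wT(\fp)=\xi$. On the other hand, $\fp$ identifies $H(A,B)$ with itself by $h_1=\Id$, so $F(\fp)$ is trivial. As $\fp$ is smooth, it is described by two Whitney systems. Theorem \ref{thm:compare} shows that $\rho(\xi)$ is trivial.
\end{proof}

\subsection{Producing Whitney systems from pseudo-isotopies}
We use the controlled $h$-cobordism theorem \cite{Quinn82}, \cite[7.2]{FQ} in the form which its proof provides. Let $H$ be a smooth 5-dimensional cobordism, and let $p\colon H\to X$ be the projection of a topological product structure. For every $\varepsilon>0$ there is a smooth handle decomposition of $H$ with only 2- and 3-handles, and a topological Whitney system for it, such that the cancellation gives a product structure whose tracks have diameter less than $\varepsilon$ under $p$.

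\begin{prop}\label{prop:cerf}
Every $F\in\ker\Sigma^{\TOP}$ equals $F(V,W)$ for some Whitney systems $V$ and $W$.
\end{prop}

\begin{proof}
We first reduce to the case of smooth $X$. Isotope $F$ so that its top fixes a ball $D^4$, and so that $F(\{0\}\times I)$ is homotopic to $\{0\}\times I$ relative to the ends. By smoothing and general position for 1-handles in a 5-manifold, we can make $F$ the identity on $D^4\times I$, rotating the top to correct the framing. Thus $F$ is supported over a compact smooth submanifold $X'$ of $X\sm\{0\}$, which we may take to be connected with connected frontier. As $\Wh_2$ commutes with direct limits, $\Sigma^{\TOP}(F)$ vanishes in $\Wh_2(\pi_1(X'))$ once $X'$ is large enough. We replace $X$ by $X'$.

Apply the controlled $h$-cobordism theorem to the smooth cobordism $X\times I$, with $p=\pr_X\circ F^{-1}$. We get a smooth pair $(A,B)$ and a Whitney system $W$ such that $F^{-1}t_W$ is small in the $X$ direction. Compressing $F^{-1}t_W$ towards $X\times\{1\}$ makes it small in both directions. By local contractibility \cite{EK}, $t_W=F$.

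Join the product decomposition to $(A,B)$ by a smooth path of handle decompositions. Relative to its ends, we may assume that it has only 2- and 3-handles, with births first and deaths last \cite[Part I, Chapter V, \S3]{HW}. We omit the deaths, at the cost of adding small dual pairs to $(A,B)$. The slides of 2-handles and of 3-handles give words $u,v\in\St$. By Lemma \ref{lem:compute}(i) they define the trivial element of $\Wh_2(\pi)$. This means that $vu$ lies in the subgroup generated by the words $w_{ij}^{\pm g}=x_{ij}^{\pm g}x_{ji}^{\mp g^{-1}}x_{ij}^{\pm g}$.

We now remove the slides (compare \cite[Part I, Chapter VI]{HW}). Just after the births we may insert a slide of 2-handles together with the slide of 3-handles which restores duality. We may also insert the three slides of a word $w_{ij}^{\pm g}$, which only permute the spheres. Either insertion begins and ends with a dual pair, up to relabelling, and takes place over a 4-ball in $X$. So by (P1) it does not change the class of $F$. The first kind lets us make $u=1$, and the second then lets us make $v=1$. Add enough dual pairs for these equalities to follow from the Steinberg relations among the handles present. By Lemma \ref{lem:steinberg}, applied to the two halves of the cobordism, the slides can be replaced by smooth isotopies of $A$ and $B$.

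We are left with a smooth path from a dual pair to $(A,B)$, followed by the Whitney moves across $W$. Moving all finger moves to the beginning, by general position, gives the two Whitney systems.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:complete}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:theta}, the image of $\theta$ is $\LL(X)$. By Lemma \ref{lem:lasso} it is central and lies in $\ker S^+$. Both invariants factor through $S^+$ by their definition, so $\ker S^+\subset\ker\Theta^{\TOP}$.

Conversely, let $F\in\ker\Theta^{\TOP}$. By Proposition \ref{prop:cerf}, $F=F(V,W)$. By Lemma \ref{lem:compute}(ii), $\wT(V,W)$ lies in the image of $\chi$. Theorem \ref{thm:compare} and Proposition \ref{prop:chi} then give $F\in\LL(X)$. Finally, $\Theta^{\TOP}$ is surjective by \cite[Theorem 1.2]{GN}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
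Here $\fa=\Z[\pi]$, so $\Theta^{\TOP}$ is an isomorphism. Its inverse gives the second map of \eqref{eq:HW}, and $\Sigma^{\TOP}$ is surjective by \cite[Theorem 1.2]{GN}.
\end{proof}

\section{Application to finite fundamental groups}\label{sec:finite}

Let $\pi$ be finite, and hence good. We use the following facts. The group $K_2(\Z[\pi])$ is finitely generated \cite{Kuku}. The group $\Wh(\pi)$ is finitely generated, and the standard involution is trivial on it modulo torsion \cite{Oliver}. The groups $L_k^s(\Z[\pi])$ are finitely generated, and finite for odd $k$ \cite{Wall}. The group of homotopy classes of self-equivalences of a finite complex with finite fundamental group is finitely presented \cite{DDK}.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
The groups $\Wh_2(\pi)$, $\Lambda$ and $\Z[\pi]\otimes\Z[\pi]$ are finitely generated and abelian. So $P(X)$ is polycyclic by Theorem \ref{thm:main}.

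Now let $X$ be closed. Its Euler characteristic is positive, and the rational homology of its universal cover has trivial $\pi$-action outside degree two. Hence every non-trivial simple $\Q[\pi]$-module occurs in $\pi_2(X)\otimes\Q$. As $\lambda$ is non-singular, $\fa\otimes\Q$ contains the augmentation ideal. So the domain of $\theta$ is rationally spanned by $1\otimes1$, on which $\theta$ vanishes. The image of $\theta$ is therefore finite.

It suffices to prove finite presentation for the group $\mathcal{M}$ of orientation-preserving mapping classes. Let $\widetilde{\mathcal{M}}$ be its quotient by pseudo-isotopy, and let $\mathcal{E}$ be the group of homotopy classes of orientation-preserving self-equivalences of $X$. The kernel of $\mathcal{M}\to\widetilde{\mathcal{M}}$ is a quotient of $P(X)$, so it is polycyclic. By the $s$-cobordism theorem \cite[7.1A]{FQ}, the kernel of $\widetilde{\mathcal{M}}\to\mathcal{E}$ is a quotient of the structure group $\mathcal{S}^s_\partial(X\times I)$. The surgery sequence places this group between $L_6^s(\Z[\pi])$ and a finitely generated abelian group of normal invariants, so it is polycyclic too.

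It remains to show that the image of $\mathcal{M}$ has finite index in the finitely presented group $\mathcal{E}$. By duality, the Whitehead torsion $\kappa$ of an element of $\mathcal{E}$ satisfies $\kappa+\ol\kappa=0$. So only finitely many torsions occur, and the simple equivalences have finite index in $\mathcal{E}$. They act on the structure set $\mathcal{S}^s(X)$, and the stabiliser of the identity is the image of $\mathcal{M}$. This set is finite by the surgery sequence \cite[11.3]{FQ}: the group $L_5^s(\Z[\pi])$ is finite, and the normal invariants which do not change the signature form the finite set $H^2(X;\Z/2)$. Thus $\mathcal{M}$ has a polycyclic normal subgroup with finitely presented quotient, and so it is finitely presented.
\end{proof}

\end{document}
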